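# Perrin-Riou Exponentials in All Hodge–Tate Weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any finite extension $K/\mathbb Q_p$, we construct a big exponential map and a regulator in which all $[K:\mathbb Q_p]$ Hodge–Tate weights vary independently, and we prove their explicit reciprocity law. They exist for every de Rham representation whose Weil–Deligne representation is sufficiently wildly ramified. Every de Rham representation has this property after almost every finite order twist from the Lubin–Tate tower. No Panchishkin, trianguline or analyticity hypothesis is made. Some ramification is necessary: for $K\ne\mathbb Q_p$, the Bloch–Kato subspaces of tame characters do not interpolate. As an application, Bloch–Kato Selmer groups of twists by Hecke characters vary in analytic families at non-ordinary primes. The construction combines Dwork's exponential with the incomplete gamma function inside $B_{\rm dR}$.

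## 1 Introduction

Let $p$ be any prime and $K$ a finite extension of $\mathbb Q_p$. Coefficients lie in a finite extension $L/\mathbb Q_p$, enlarged as needed, and $\Sigma$ is the set of embeddings $K\to L$.

### 1.1 Statement of Main Results

Put $\Gamma^*(m)=(m-1)!$ for $m\ge1$ and $\Gamma^*(m)=(-1)^m/(-m)!$ for $m\le0$. Euler systems give rise to $p$-adic $L$-functions because Bloch–Kato exponentials can be interpolated. The simplest instance is the following case of [PR94].

**Theorem 1.1** (Perrin-Riou). *Let $p$ be odd, let $\eta$ be a character of ${\rm Gal}(\mathbb Q_p(\mu_{p^\infty})/\mathbb Q_p)$ of conductor $p^n>1$, and let $x\in D_{\rm dR}(\eta)$. On each residue class modulo $p-1$, the classes $\Gamma^*(m)p^{nm}\exp(xt^{-m})$ with $m\ge1$ are values of one analytic family. At $m\le0$, the value of this family has dual exponential $-\Gamma^*(m)p^{nm}xt^{-m}$.*

The second assertion is the explicit reciprocity law. The cyclotomic theory was completed for crystalline representations and extended to de Rham ones in [Col98, Ber03, Nak14]. Rodrigues Jacinto [RJ18] obtained analytic functions near characters of large conductor. Singhal [Sin26] has recently computed syntomic cohomology in the cyclotomic tower, aiming at a regulator with no restriction on weights. For Lubin–Tate towers there are big exponentials and regulators for $K$-analytic representations and their duals [BF17, ScV23, SaV24].

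In all of this work the Hodge–Tate weights move along a single line. Over $K\neq\mathbb Q_p$ there are $[K:\mathbb Q_p]$ directions, and critical $L$-values typically occur where the weights have mixed signs. No subrepresentation then cuts out the Bloch–Kato subspace, and it has been unclear whether these subspaces form a family at all; see [Man24] and the introduction of [BKNO26]. For quadratic $K$ and conjugate self-dual characters, integral families exist along the anticyclotomic line [BKO21, BKNO26]. On the automorphic side, [AI24, FW23] construct locally analytic $p$-adic $L$-functions at non-split primes, for sufficiently ramified characters.

This paper gives a theory in all the weights at once. Let $G^u$ be the upper ramification subgroups of $G_{\mathbb Q_p}$, and let $u_K\ge0$ be minimal with $G^{u_K+}\subset G_K$.

**Definition.** A de Rham representation of $G_K$ is *wild* if $G^{u_K+}$ fixes no non-zero vector of its Weil–Deligne representation.

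If $K/\mathbb Q_p$ is tame, this says that wild inertia has no invariants.

Fix crystalline characters $\delta_1,\dots,\delta_r$ of $G_K$ which include the Lubin–Tate characters $\chi_\sigma=\sigma\circ\chi_{\rm LT}$ for all $\sigma\in\Sigma$. For $k\in\mathbb Z^r$ put $\delta^k=\prod\delta_j^{k_j}$ and $V(k)=V\otimes\delta^k$. Let $\mathcal A_N$ be the ring of functions $\mathbb Z^r\to L$ given on each coset $k_0+N\mathbb Z^r$ by an element of the Tate algebra $L\langle (k-k_0)/N\rangle$. For sufficiently divisible $N$, the $V(k)$ are the fibres of a continuous representation $V_N=V\otimes_L\mathcal A_N$.

**Theorem A.** *Let $V$ be a wild de Rham representation of $G_K$, and put $D=D_{\rm dR}(V)$. For sufficiently divisible $N$ there is a unique $\mathcal A_N$-linear map*
$$\mathrm{Exp}_V:\mathcal A_N\otimes_L D\longrightarrow H^1(K,V_N)$$
*such that, for all $\sigma\in\Sigma$, $x\in D_\sigma$ and $k\in\mathbb Z^r$, with $m=m_\sigma(k)$,*
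$$\mathrm{Exp}_V(x)(k)=\Gamma^*(m)\exp(\mathfrak c^m x\otimes\mathbf d^k)\qquad\text{if }m\ge1.$$
*It satisfies the explicit reciprocity law*
$$\exp^*\big(\mathrm{Exp}_V(x)(k)\big)=-\Gamma^*(m)\,\mathfrak c^m x\otimes\mathbf d^k\qquad\text{if }m\le0 .$$
*Here:*

- *$w_\sigma(k)$ is the $\sigma$-weight of $\delta^k$, and $[a_\sigma,b_\sigma]$ is a fixed interval of integers containing the $\sigma$-weights of $V$;*
- *$n_\sigma(k)=a_\sigma+w_\sigma(k)$ and $m_\sigma(k)=b_\sigma+w_\sigma(k)$;*
- *$\mathfrak c$ acts on the part of $D$ with ramification break $u$ (see §3.2) by a fixed $c_u\in L$ of valuation $u+1$;*
- *$\mathbf d^k=\prod\mathbf d_j^{k_j}$, where $\mathbf d_j$ is a basis of $D_{\rm dR}(\delta_j)$ whose Hodge–Tate periods have absolute value one (Lemma 3.1).*

Neither formula restricts the weights at the other embeddings, so the theorem covers every pattern of signs. Duality gives the regulator.

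**Corollary B.** *The module $H^1(K,V_N)$ is projective of rank $[K:\mathbb Q_p]\dim V$, with fibre $H^1(K,V(k))$ at $k$. There is an $\mathcal A_N$-linear map $\mathcal L_V:H^1(K,V_N)\to\mathcal A_N\otimes_LD$ such that, with $n=n_\sigma(k)$,*
$$\mathcal L_V(\kappa)(k)_\sigma\otimes\mathbf d^k=\Gamma^*(1-n)\,\mathfrak c^{1-n}\cdot\begin{cases}\exp^*(\kappa(k))_\sigma& n\le0,\\ X_\sigma& n\ge1\text{ and }\kappa(k)=\exp X.\end{cases}$$
*On $D_\sigma$ one has $\mathcal L_V\circ\mathrm{Exp}_V=(-1)^{n-1}n(n+1)\cdots(m-1)\,\mathfrak c^{1+m-n}$. So both maps are isomorphisms away from finitely many hyperplanes, and everywhere if $a_\sigma=b_\sigma$ for all $\sigma$.*

**Remark 1.2.** Let $V$ be *any* de Rham representation, and let $K_\infty/K$ be the Lubin–Tate tower. Choose $v>u_K$ such that $G^v$ acts trivially on the Weil–Deligne representation of $V$. The image of $G^v$ in ${\rm Gal}(K_\infty/K)$ is open. So all but finitely many finite order characters $\eta$ of this group are non-trivial on $G^v$, and for these $V\otimes\eta$ is wild. Taking the $\delta_j$ to be the $\chi_\sigma$, Corollary B gives a regulator in $[K:\mathbb Q_p]$ variables,
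$$H^1_{\rm Iw}(K_\infty/K,V)\longrightarrow\mathcal A_N\otimes_LD_{\rm dR}(V\otimes\eta).$$

Without ramification, Theorem A fails in a way that no Euler factor can repair.

**Theorem C.** *Suppose $K\ne\mathbb Q_p$, and let the $\delta_j$ be the $\chi_\tau$ for $\tau\in\Sigma$. Let $V$ be a de Rham character whose Weil–Deligne representation is tame, for instance a crystalline character. Fix $\sigma\in\Sigma$ and $M\ge2$. Let $\mathcal C$ be the set of $k$ for which $V(k)$ has $\sigma$-weight $\ge M$ and all other weights $\le-M$. If $\kappa\in H^1(K,V_N)$ satisfies $\kappa(k)\in H^1_f(K,V(k))$ for all $k\in\mathcal C$, then $\kappa(k)=0$ for all $k\in\mathcal C$.*

Thus, for a tame extension $K\neq\mathbb Q_p$, the Bloch–Kato lines of a character interpolate over $\mathcal C$ if and only if the character is wildly ramified. For $K=\mathbb Q_{p^2}$ this means conductor at least $p^2$, which is the hypothesis of [AI24] for inert $p\ge5$.

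There are global consequences. Let $E$ be a number field, and let $V$ be a finitely ramified representation of $G_E$ which is de Rham and wild at every place above $p$. Let $\psi_1,\dots,\psi_s$ be $p$-adic algebraic Hecke characters, crystalline at $p$, and put $\psi^k=\prod\psi_j^{k_j}$. Say that $k,k'\in\mathbb Z^s$ lie in the same *chamber* if, for each $\sigma:E\to L$, both have $n_\sigma\ge1$, or both have $m_\sigma\le0$, or $m_\sigma(k)=m_\sigma(k')$. There are finitely many chambers.

**Corollary D.** *For sufficiently divisible $N$ and each chamber, there is a perfect complex of $\mathcal A_N$-modules whose derived fibre at every $k$ in the chamber has $H^1=H^1_f(E,V\otimes\psi^k)$. In particular, if $s=1$, then $\dim H^1_f(E,V\otimes\psi^k)$ is periodic in $k$ for $k\gg0$.*

**Corollary E.** *Let $E$ be a CM field. Let $V$ be the restriction of a totally even Artin representation of $E^+$, wild at the places of $E$ above $p$. Suppose that $\psi_1=\chi_{\rm cyc}$ and that the infinity types of the $\psi_j$ form a $\mathbb Q$-basis of all infinity types. Then there is an $N$ such that $H^1_f(E,V\otimes\psi^k)=0$ for a density one set of those $k\in\mathbb Z\times(N\mathbb Z)^{s-1}$ for which $\psi^k$ is critical.*

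Here $\psi^k$ is *critical* if the embeddings at which it has weight $\geq 1$ form a CM type. Nothing is assumed about the splitting of $p$ in $E$.

### 1.2 Algebraic Numbers as Exponentials

Let $y=[p^\flat]/p-1$, a uniformiser of $B_{\rm dR}^+$. In §2.1 we define rings $B_\rho\subset B_{\rm dR}^+$ of series bounded on $|y|<\rho$. An algebraic number, viewed in $B_{\rm dR}^+$, converges up to a radius given by its ramification. The main technical input is that its first singularity is that of an exponential, as in the identity $\zeta_{p^n}=\exp(-t/p^n)[\varepsilon^{1/p^n}]$.

**Theorem F.** *Let $u\ge0$, and let $\alpha\in\overline{\mathbb Q}_p$ be fixed by $G^{u+}$.*

1. *One has $\alpha\in B_\rho$ for all $\rho<p^{-u}$.*
2. *Suppose that $u>0$ and that the $G^u$-conjugates of $\alpha$ sum to zero. Then, for some $\rho>p^{-u}$, there is a finite expansion $\alpha=\sum_i\exp(z_i)f_i$ in $L\otimes B_{\rm dR}^+$, with $f_i\in L\otimes B_\rho$ and*
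$$z_i=\lambda_i\beta_iy,\qquad\beta_i\in A_{\inf}^\times,\quad\lambda_i\in L,\quad|\lambda_i|=p^{u-\frac1{p-1}}.$$

The rings $B_\rho$ and part (1) are in substance due to Colmez [Col08]. The proof of (2) applies Dwork's splitting function [Dwo62] on the discs which Abbes and Saito [AS02] use to describe ramification.

### 1.3 Idea of Proof of Theorem A

The class $\exp(X)$ depends only on the polar part of $X$. By Theorem F, the element $\mathfrak c^mx\otimes\mathbf d^k$ is a sum of terms $z^{-m}\exp(z)f(k)$ with $f$ analytic in $k$. For $m\ge1$,
$$\Gamma(m)z^{-m}\exp(z)=\sum_{j\ge0}\frac{(m-1)\cdots(m-j)}{z^{j+1}}+\sum_{j\ge0}\frac{z^j}{m(m+1)\cdots(m+j)}.\tag{1}$$
The first series is the asymptotic expansion of the incomplete gamma function. It is $p$-adically analytic in $m$ just beyond the radius of convergence of $\exp(z)$, where $f$ still converges. This gives the interpolation. The second series has simple poles at $m=0,-1,\dots$, and their residues give the reciprocity law.

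Working directly with the fundamental exact sequence is in the spirit of [Col98], and the idea of interpolating only near very ramified points appears in [RJ18, AI24]. We use no $(\varphi,\Gamma)$-modules and no results of [Sin26].

### 1.4 Future Applications

For elliptic units at a non-split prime, Remark 1.2 gives a two-variable locally analytic function. It interpolates dual exponentials in one range and $p$-adic logarithms in another. I have not compared it with the function of [AI24].

Three limitations should be stated.

- The integer $N$ is not made explicit. For $K=\mathbb Q_p$ and very ramified twists, [RJ18] gives explicit discs.
- The results hold after inverting $p$. However, elements of $\mathcal A_N$ are bounded, so the denominators in Theorem A are bounded independently of all the weights.
- Sharpness of the threshold $u_K$ is proved only for tame $K\ne\mathbb Q_p$.

### 1.5 Summary of Sections

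Section 2 sets up the norms and bounds the fundamental exact sequence. Section 3 proves Theorem F and applies it to $D_{\rm dR}(V)$. Section 4 proves Theorem A and its corollaries, and Section 5 proves Theorem C.

### Notation

1. $C$ is the completion of $\overline{\mathbb Q}_p$, with $|p|=1/p$. For $a\in C^\flat$ put $|a|=|a^\sharp|$. The symbols $A_{\inf}$, $\theta$, $t=\log[\varepsilon]$, $B_{\rm cris}$, $B_{\rm st}$ and $B_{\rm dR}$ are as usual, and $B_e=B_{\rm cris}^{\varphi=1}$.
2. Unmarked tensor products are over $\mathbb Q_p$ and carry the tensor product norm. We identify $V(k)$ with $V$ as a vector space, with $g$ acting by $\delta^k(g)g$.
3. The cyclotomic character has weight $1$. The idempotent of $L\otimes K$ attached to $\sigma$ is $\epsilon_\sigma$, and a subscript $\sigma$ denotes the corresponding component.
4. An element $\omega$ of a commutative Banach $L$-algebra $R$ is *topologically torsion* if $\omega^{n!}\to1$. Such elements form a group which is closed under taking roots. It contains $\mathcal O_L^\times$ and every $\omega$ with $\|\omega-1\|<1$. For such $\omega$, the function $k\mapsto\omega^k$ lies in $\mathcal A_N\hat\otimes_LR$ once $N$ is sufficiently divisible.
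5. *By density* means that a Banach-valued Tate series vanishing on a $p$-adically dense set of $\mathbb Z_p$-points is zero. The lattice points in a translate of an open real cone form such a set.

## 2 Preliminaries

### 2.1 Norms on $B_{\rm dR}$

Let $\mathbf A\subset B_{\rm dR}^+$ be the ring of series $\sum_{n\ge0}b_ny^n$ with $b_n\in A_{\inf}$. Since $py$ generates $\ker\theta$ in $A_{\inf}$, we have $\theta(\mathbf A)=\mathcal O_C$ and $\mathbf A\cap\ker\theta=y\mathbf A$.

**Definition.** For $0<\rho\le1$ and $f\in B_{\rm dR}$, let $\|f\|_\rho\in[0,\infty]$ be the infimum of $\sup_n|a_n|\rho^n$ over all expressions
$$f=\sum_{n\gg-\infty}[a_n]b_ny^n,\qquad a_n\in C^\flat,\ b_n\in\mathbf A.$$
Put $B_\rho=\{f\in B_{\rm dR}^+:\|f\|_\rho<\infty\}$.

**Lemma 2.1.** *The function $\|\cdot\|_\rho$ is ultrametric and submultiplicative. Multiplication by $y$, $[a]$ and $p$ scales it by $\rho$, $|a|$ and $|p|$ respectively. Every $f$ has an expansion $\sum[a_n]y^n$, and for any such expansion $\|f\|_\rho=\sup|a_n|\rho^n$. The ring $B_\rho$ is a Banach algebra mapping continuously to each $B_{\rm dR}^+/y^n$, and the unit ball of $B_1$ is $\mathbf A$.*

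*Proof.* If $|a'|\le|a|$, then $[a]b+[a']b'\in[a]\mathbf A$. Also $p\in[p^\flat]\mathbf A^\times$. This gives the first two sentences.

Suppose an expression for $f$ starts below the $y$-adic order of $f$. Its first coefficient is then zero or has $b_n\in y\mathbf A$, so the first term can be absorbed into the next without increasing the supremum. Hence $|\theta(f)|\le\|f\|_\rho$ for $f\in B_{\rm dR}^+$.

Expansions $\sum[a_n]y^n$ exist because $a\mapsto a^\sharp$ is surjective. Subtracting one term at a time and using the bound on $\theta$ gives $|a_n|\rho^n\le\|f\|_\rho$ for all $n$. This proves the formula for the norm, and identifies the unit ball of $B_1$.

A series $\sum_if_i$ with $\|f_i\|_\rho\to0$ can be summed coefficientwise. Indeed, $\sum_i[a_{i,n}]$ converges in $[a]A_{\inf}$, where $a$ is a term of largest absolute value, and the same applies to the tails. So $B_\rho$ is complete. Its unit ball is bounded modulo $y^n$, which gives continuity. ∎

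In particular $B_\rho[1/y]\cap B_{\rm dR}^+=B_\rho$.

**Lemma 2.2.** *Let $\rho<\rho'\le1$ and $f\in B_{\rho'}^\times$. Then $\|f\|_\rho=|\theta(f)|$. If $|\theta(f)|=1$, then $f$ is topologically torsion in $B_\rho$.*

*Proof.* Choose $\rho<\rho''<\rho'$, and write $\|\cdot\|$ for $\|\cdot\|_{\rho''}$. For a non-zero element of $B_{\rho'}$, the supremum in Lemma 2.1 is attained, say first at the index $n$. The element is then $f_1+y^nf_2$, where $f_1$ has strictly smaller norm and $\|f_2\|=|\theta(f_2)|$. Multiplying two such expressions shows that $\|\cdot\|$ is multiplicative on $B_{\rho'}$.

So $\|f\|\,\|f^{-1}\|=1$. Since $\theta$ is contracting, $\|f\|=|\theta(f)|$. If $f=\sum[a_n]y^n$, it follows that $\|f/[a_0]-1\|_\rho\le\rho/\rho''<1$.

If $|a_0|=1$, choose $M$ with $|a_0^M-1|<1$. Then $[a_0]^M-1\in[a']+pyA_{\inf}$ for some $a'$ with $|a'|<1$. This has norm less than $1$. ∎

**Lemma 2.3.** *For $\rho<1$, we have $t\in yB_\rho^\times$, $|\theta(t/y)|=p^{-p/(p-1)}$ and $B_{\rm st}\subset B_\rho[1/y]$.*

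*Proof.* We have $[\varepsilon^{1/p}]-1\in[a]+pyA_{\inf}$ with $|a|=p^{-1/(p-1)}>\rho/p$. So this element is a unit of $B_\rho$. Its product with a generator of $\ker\theta$ is $[\varepsilon]-1$, which therefore lies in $yB_\rho^\times$ and has norm $\rho\,p^{-p/(p-1)}$. The logarithm series now gives $\|t/([\varepsilon]-1)-1\|_\rho<1$.

Finally, the divided powers of $py$ lie in $\mathbf A$, so $A_{\rm cris}\subset\mathbf A$. Also $\log(1+y)\in B_\rho$. ∎

### 2.2 Regular Parts

Fix a $\mathbb Q_p$-linear projection ${\rm pr}:C\to\mathbb Q_p$ of norm one. By the fundamental exact sequence,
$$B_{\rm dR}=B_e\oplus\{f\in B_{\rm dR}^+:{\rm pr}\,\theta(f)=0\}.$$
Let ${\rm reg}$ be the projection onto the second summand.

**Lemma 2.4.** *For $\rho<1$, one has $\|{\rm reg}f\|_\rho\le p\|f\|_\rho$.*

*Proof.* Put $r=p^{-1/(p-1)}$. The logarithm maps $\{|x-1|\le r\}$ onto $\{|x|\le r\}$. Given $a\in\mathcal O_C$, we may therefore choose $\eta\in1+\mathfrak m_{C^\flat}$ with
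$$|\eta^\sharp-1|\le r,\qquad p\log\eta^\sharp=a\,\theta(t/y).$$
Put $U_a=p\log[\eta]/t\in B_e$, so that $\theta(yU_a)=a$. For every $\rho<1$ we have $\|[\eta]-1\|_\rho\le r$, and hence $\|\log[\eta]\|_\rho\le r$. By Lemmas 2.2 and 2.3, $\|yU_a\|_\rho\le1$ for every $\rho<1$. Thus $yU_a\in\mathbf A$.

For $b\in\mathbf A$ and $j\ge1$ we get
$$y^{-j}b-U_{\theta(b)}U_1^{j-1}\in y^{1-j}\mathbf A.$$
By induction, $\mathbf A[1/y]\subset B_e+\mathbf A$.

Now let $f=\sum[a_n]y^n$. For $n<0$ we have $|a_n|\le\|f\|_\rho$. So the polar part of $f$ lies in $p^i\mathbf A[1/y]$ for some $i$ with $|p^i|\le p\|f\|_\rho$. Hence $f\in B_e+f'$, where $f'\in B_{\rm dR}^+$ and $\|f'\|_\rho\le p\|f\|_\rho$. Finally, ${\rm reg}f=f'-{\rm pr}\,\theta(f')$. ∎

### 2.3 Galois Cohomology

We use the following standard facts about a de Rham representation $W$ [BK90, Kat93].

1. For $X\in D_{\rm dR}(W)$, the class $\exp(X)$ is represented by $g\mapsto(1-g)R$, for any $R\in B_{\rm dR}^+\otimes W$ with $X-R\in B_e\otimes W$.
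2. The element $\exp^*(\kappa)$ is the unique $X\in D_{\rm dR}(W)$ such that $\kappa$ and $g\mapsto\log\chi_{\rm cyc}(g)X$ agree in $H^1(K,B_{\rm dR}\otimes W)$.
3. One has ${\rm inv}(\exp(X')\cup\kappa)=[X',\exp^*\kappa]$, where $[\,,]$ is the de Rham pairing. See [SaV24] for the sign.
4. If $1$ is not an eigenvalue of $\varphi$ on $D_{\rm cris}(W)$ or on $D_{\rm cris}(W^*(1))$, then $\exp$ identifies $D_{\rm dR}(W)/{\rm Fil}^0$ with $H^1_f=\ker\exp^*$.

For a family of representations over an affinoid algebra, local cohomology and global cohomology with restricted ramification are perfect complexes in degrees $[0,2]$. Their formation commutes with derived base change [Pot13, §1].

## 3 Exponential Expansions

### 3.1 Proof of Theorem F

Let $F$ be the Galois closure of $\mathbb Q_p(\alpha)$, and $F_0\subset A_{\inf}[1/p]$ its maximal unramified subfield. We may assume $F\ne F_0$. Choose a uniformiser $\varpi$ of $F$, with Eisenstein polynomial $P\in\mathcal O_{F_0}[X]$.

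The element $P([\varpi^\flat])$ generates $\ker\theta$, so it equals $p\beta y$ with $\beta\in A_{\inf}^\times$. The substitution $X\mapsto[\varpi^\flat]$ extends to the $P$-adic completion $F[[P]]$ of $F_0[X]$. By Hensel's lemma, it restricts to the usual inclusion $F\subset B_{\rm dR}^+$.

We work in one factor of $L\otimes F_0$ at a time, so that $P\in L[X]$. Then $L\otimes_{F_0}F$ is the ring of functions on the roots of $P$. Likewise $L\otimes_{F_0}F[[P]]$ is the product of the completed local rings of the line at these roots.

Functions on the affinoid $Z_r=\{|P(X)|\le r\}$ are the series $\sum b_n(X)P^n$ with $\deg b_n<\deg P$ and $\|b_n\|r^n\to0$. This gives the following criterion.

$(*)$ *If an element of $L\otimes_{F_0}F[[P]]$ is the collection of Taylor series of a function on $Z_{\rho/p}$, then its image lies in $L\otimes B_\rho$.*

Let $u_F\le u$ be the largest upper break of $F/\mathbb Q_p$, and let $H$ be the last non-trivial ramification group. Let $s_0$ be the least distance between two roots of $P$. The roots within distance $s_0$ of a root $\varpi_1$ form its $H$-orbit. On the disc $|X-\varpi_1|\le s_0$, the maximum of $|P|$ is
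$$r_0=\prod_{P(\varpi')=0}\max(s_0,|\varpi_1-\varpi'|)=p^{-u_F-1},$$
by the formula for the Herbrand function in [Ser79, IV, §3, Lemma 3].

For $r<r_0$, the affinoid $Z_r$ is a disjoint union of discs, each containing one root. Locally constant functions on it are analytic, so $(*)$ proves part (1).

For part (2) we may assume $\alpha\ne0$. Then $u=u_F>0$. For $r$ slightly larger than $r_0$, the affinoid $Z_r$ is a disjoint union of discs, one for each $H$-orbit of roots. The function $\alpha$ sums to zero on each orbit. By linearity, we may replace it by a function supported on one orbit and given there by a non-trivial character of $H$.

Let $x=(X-\varpi_1)/\lambda$, with $|\lambda|=s_0$, be a coordinate on the corresponding disc. Let $x_h$, for $h\in H$, be the roots in this coordinate. The map $h\mapsto\bar x_h$ embeds $H$ in the additive group of the residue field [Ser79, IV, §2]. Moreover,
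$$P=\mu Q,\qquad|\mu|=r_0,\qquad Q\in\mathcal O_L[x],\qquad\bar Q=\prod_h(x-\bar x_h).$$

Choose $\pi_0$ with $\pi_0^{p-1}=-p$. Dwork's series $\Theta(Y)=\exp(\pi_0(Y-Y^p))$ has radius of convergence greater than $1$. The number $\zeta=\Theta(1)$ is a primitive $p$-th root of unity, and $\Theta(a)=\zeta^a$ whenever $a^p=a$ [Dwo62]. On the residue disc of such an $a$,
$$\Theta(Y)=\zeta^a\exp(\pi_0(Y-Y^p)),\tag{2}$$
since both sides are analytic there, satisfy the same first order differential equation, and agree at $a$.

Write our character as $h\mapsto\zeta^{\nu(h)}$, with $\nu:H\to\mathbb F_p$ surjective. A suitable multiple $\bar Y$ of the additive polynomial $\prod_{h\in\ker\nu}(x-\bar x_h)$ satisfies $\bar Y(\bar x_h)=\nu(h)$. Then $\bar Y^p-\bar Y$ has degree $|H|$ and vanishes at every $\bar x_h$. So it equals $\bar\gamma\bar Q$ with $\bar\gamma\ne0$. Choose lifts $Y\in\mathcal O_L[x]$ and $\gamma\in\mathcal O_L^\times$, and put
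$$f(x)=\Theta(Y(x))\,\exp\big(\pi_0(Y^p-Y-\gamma Q)\big).$$
The polynomial $Y^p-Y-\gamma Q$ has coefficients in $\mathfrak m_L$. Hence $f$ converges on a disc of radius greater than $1$. By (2), its Taylor series at $x_h$ is $\zeta^{\nu(h)}\exp(-\pi_0\gamma Q)$.

Extend $f$ by zero to the other discs of $Z_r$. By $(*)$, the element $\alpha\exp(-z)$ lies in $L\otimes B_\rho$ for some $\rho>p^{-u}$, where $z=\pi_0\gamma\mu^{-1}p\beta y$. Finally, $|\pi_0\gamma\mu^{-1}p|=p^{u-1/(p-1)}$. ∎

### 3.2 Periods

By Theorem F(1), the Galois closure of $K$ lies in $B_\rho$ for $\rho<p^{-u_K}$. In particular, $\epsilon_\sigma\in L\otimes B_\rho$ for such $\rho$.

**Lemma 3.1.** *Let $\delta$ be a crystalline character with weights $w_\sigma$. There is a basis $\mathbf d$ of $D_{\rm dR}(\delta)$ over $L\otimes K$ with components $\mathbf d_\sigma=t^{-w_\sigma}\omega_\sigma$, such that $\theta(\omega_\sigma)$ has absolute value one in every factor of $\epsilon_\sigma(L\otimes C)$. For any such basis and any $\rho<p^{-u_K}$, the element $\omega_\sigma$ is topologically torsion in $\epsilon_\sigma(L\otimes B_\rho)$.*

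*Proof.* The group $G_K$ permutes the factors of $\epsilon_\sigma(L\otimes C)$ transitively, and $\delta$ takes values in $\mathcal O_L^\times$. So for any basis, $|\theta(\omega_\sigma)|$ is the same in all factors, and we can rescale. Two normalised choices of $\omega_\sigma$ differ by an element of $\mathcal O_L^\times$.

The character $\delta$ is an unramified character times a product of powers of the $\chi_\tau$, so we may treat these separately. An unramified character has a period in $(\mathcal O_L\otimes_{\mathbb Z_p} W(\overline{\mathbb F}_p))^\times$. Some power of it is congruent to $1$ modulo $\mathfrak m_L$.

The character $\chi_\tau$ has the period $(\tau\otimes1)b$, where $b\in(K\otimes B_{\rm cris})^\times$ is a period of $\chi_{\rm LT}$. Choose $\rho<\rho'<p^{-u_K}$. The ring $K\otimes B_{\rho'}[1/y]$ is a product of copies of $B_{\rho'}[1/y]$. In each copy, $b$ is a power of $t$ times a unit of $B_{\rho'}$. By Lemma 2.2, some power of that unit is a power of $p$ times a topologically torsion element of $B_\rho$. The normalisation removes the power of $p$. ∎

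Now let $V$ be de Rham. By the $p$-adic monodromy theorem [Ber02], it is semistable over a finite Galois extension $F/\mathbb Q_p$ containing $K$. With $D_{\rm st}=(B_{\rm st}\otimes V)^{G_F}$, we have
$$D=(F\otimes_{F_0}D_{\rm st})^{{\rm Gal}(F/K)}.$$

For $u>u_K$, let $e_u$ be the projector onto $G^{u+}$-invariants minus the projector onto $G^u$-invariants. It acts on $F$ and on $D_{\rm st}$. The operators $e_u\otimes1$ and $1\otimes e_u$ preserve $D$, because ramification subgroups are normal. They agree on $D$, because $h\otimes1$ agrees there with $1\otimes h^{-1}$. Their common image $D_{(u)}$ is the *part of break $u$*.

If $V$ is wild, then $D=\bigoplus_uD_{(u)}$ and $D_{\rm cris}(V)=0$. Wildness passes to subquotients, duals and crystalline twists. The decomposition by breaks is compatible with duality.

**Proposition 3.2.** *Let $x\in D_\sigma\cap D_{(u)}$. For some $\rho$ with $p^{-u}<\rho<p^{-u_K}$, there is a finite expansion*
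$$t^{b_\sigma}x=\sum_i\exp(z_i)f_i,\qquad f_i\in\epsilon_\sigma(B_\rho\otimes V),$$
*with the $z_i$ as in Theorem F(2).*

*Proof.* Write $x=\sum_j\alpha_j\,\epsilon_\sigma v_j$, with $\alpha_j\in e_uF$ and $v_j\in D_{\rm st}$. Each $\epsilon_\sigma v_j$ lies in $F\cdot D_\sigma$, and ${\rm Fil}^{-b_\sigma}D_\sigma=D_\sigma$. So $t^{b_\sigma}\epsilon_\sigma v_j$ lies in $B_{\rm dR}^+\otimes V$. By Lemma 2.3 it also lies in $B_\rho[1/y]\otimes V$, and hence in $B_\rho\otimes V$. Now apply Theorem F(2) to each $\alpha_j$. ∎

## 4 The Big Exponential

### 4.1 The Construction

By linearity, it is enough to treat a basis vector $x\in D_\sigma\cap D_{(u)}$. Take $\rho$, $z_i$ and $f_i$ from Proposition 3.2, and write $m=m_\sigma\in\mathcal A_N$. Write the $\sigma$-component of $\mathbf d^k$ as $t^{-w_\sigma(k)}\omega^k$. Put
$$f_i(k)=(c_uz_i/t)^{m(k)}\omega^kf_i.$$
For every $k\in\mathbb Z^r$, we then have
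$$X(k):=\mathfrak c^{m}x\otimes\mathbf d^k=\sum_iz_i^{-m}\exp(z_i)f_i(k).\tag{3}$$

Now $c_uz_i/t=c_u\lambda_i\cdot\beta_iy/t$, where $|c_u\lambda_i|=p^{-p/(p-1)}$ and $|\theta(\beta_iy/t)|=p^{p/(p-1)}$. By Lemmas 2.2 and 2.3, this element is topologically torsion. By Lemma 3.1, so are the factors of $\omega^k$. For sufficiently divisible $N$, the function $k\mapsto f_i(k)$ therefore lies in $\mathcal A_N\hat\otimes_L(B_\rho\otimes V)$.

**Construction 4.1.** Guided by (1), put $R=R^-+R^+$, where
$$R^-=\sum_i\sum_{j\ge0}(m-1)\cdots(m-j)\,{\rm reg}\big(z_i^{-j-1}f_i(k)\big),\qquad R^+=\sum_i\sum_{j\ge0}\frac{z_i^jf_i(k)}{m(m+1)\cdots(m+j)}.$$

**Lemma 4.2.** *If $p^a\mid N$ with $a$ large, then $R^-$ converges in $\mathcal A_N\hat\otimes_L(B_\rho\otimes V)$.*

*Proof.* On a coset where $m\equiv m_0\pmod N$, the norm of $m-i$ is at most $\max(|m_0-i|,p^{-a})$. So $(m-1)\cdots(m-j)$ has valuation at least
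$$\sum_{b=1}^a\lfloor j/p^b\rfloor\ \ge\ j\,\frac{1-p^{-a}}{p-1}-a.$$
Division by $z_i$ scales the norm by $p^{1/(p-1)}p^{-u}/\rho$. By Lemma 2.4, the $j$-th term has norm
$$O\Big(\big(p^{p^{-a}/(p-1)}\,p^{-u}/\rho\big)^j\Big).$$
Since $\rho>p^{-u}$, this tends to zero for large $a$. ∎

For $\ell\ge1$ put
$$\mathcal M_\ell=\mathcal A_N\hat\otimes_L\big((B_{\rm dR}^+/y^\ell)\otimes V\big).$$
It carries a continuous action of $G_K$, twisted by $\delta^k$, and contains $V_N$ as a closed submodule. Modulo $y^\ell$, the series $R^+$ is a finite sum. So $R$ is an element of $\mathcal M_\ell$ divided by $m(m+1)\cdots(m+\ell-1)$. Its residue along $m=-j$ is $\Gamma^*(-j)Y_j$, where
$$Y_j=\sum_iz_i^j\exp(z_i)f_i(k)\pmod{m+j}.\tag{4}$$

**Proposition 4.3.** *The formula $\kappa_g=(1-g)R$ defines a continuous cocycle $G_K\to V_N$, independent of $\ell$. If $m(k)\ge1$, its value at $k$ represents $\Gamma(m)\exp(X(k))$.*

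*Proof.* Suppose $m(k)\ge1$. By (1) and (3), the element $\Gamma(m)X(k)-R(k)$ lies in $B_e\otimes V$, while $R(k)$ lies in $B_{\rm dR}^+\otimes V$. So $\kappa_g(k)$ lies in $V$ and represents $\Gamma(m)\exp(X(k))$. By density, $\kappa_g$ is independent of $\ell$ and takes values in $V_N$ after clearing denominators. Taking $\ell=1$ gives $\kappa_g\in m^{-1}V_N$.

It remains to remove the pole along $m=0$. Since $\kappa_g$ has no pole along $m=-1$, the residue $Y_1$ is $G_K$-invariant in $\mathcal M_2/(m+1)$.

Let $e\in\mathbb Z^r$ be the basis vector corresponding to $\chi_\sigma$, so that $m(k-e)=m(k)-1$. Let $t^{-1}\omega^e$ be the $\sigma$-component of its period. The definition of $f_i(k)$ gives
$$Y_1(k-e)=c_u^{-1}\,t\,\omega^{-e}\,Y_0(k).$$
The group $G_K$ acts on $t\omega^{-e}$ through $\chi_\sigma$. Multiplication by this element therefore intertwines the actions at $k$ and at $k-e$. It also embeds $\epsilon_\sigma\mathcal M_1/(m)$ in $\mathcal M_2/(m)$. Hence $Y_0$ is invariant in $\mathcal M_1/(m)$, and so $\kappa_g\in V_N$.

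Finally, $m\kappa_g=(1-g)(mR)$ is continuous in $g$, and multiplication by $m$ is a closed embedding of $V_N$. ∎

Define $\mathrm{Exp}_V(x)=[\kappa]$. This proves the first formula of Theorem A.

### 4.2 The Explicit Reciprocity Law

Suppose $m(k_0)=-j\le0$. Restrict to the line $k=k_0+se$, on which $m=s-j$, and expand $R$ in $s$. The expansions for different $\ell$ are compatible. By (3) and (4), they give
$$R=\frac{\Gamma^*(-j)X(k_0)}{s}+R_0+O(s),\qquad R_0\in B_{\rm dR}^+\otimes V.$$

On this line, $g$ acts by $\chi_\sigma(g)^s$ times its action on $V(k_0)$. Since $X(k_0)$ is invariant, the constant term of $(1-g)R$ is
$$\kappa_g(k_0)=-\Gamma^*(-j)\log\chi_\sigma(g)\,X(k_0)+(1-g)R_0.$$

The element $\omega^e$ is topologically torsion, so it has a logarithm. As $t^{-1}\omega^e$ is a period of $\chi_\sigma$,
$$(g-1)\log\omega^e=\epsilon_\sigma\big(\log\chi_{\rm cyc}(g)-\log\chi_\sigma(g)\big).$$
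So in $H^1(K,B_{\rm dR}\otimes V(k_0))$ we may replace $\log\chi_\sigma$ by $\log\chi_{\rm cyc}$. By §2.3(2),
$$\exp^*(\kappa(k_0))=-\Gamma^*(-j)X(k_0).$$
This is the second formula of Theorem A. ∎

### 4.3 The Regulator

**Lemma 4.4.** *The module $H^1(K,V_N)$ is projective of rank $[K:\mathbb Q_p]\dim V$, and its formation commutes with base change.*

*Proof.* By perfectness and Tate's Euler characteristic formula, it suffices to show that $H^0$ and $H^2$ vanish at every closed point of $\mathcal A_N$. Suppose they do not, at a point with character $\delta$. By Tate duality, $\delta^{-1}$ or $\delta^{-1}\chi_{\rm cyc}$ is a subquotient of $V$. Hence $\delta$ is de Rham and wild.

On inertia, $\delta=\delta^{k_0}\prod_\sigma(\chi_\sigma^N)^{s_\sigma}$ with $|s_\sigma|\le1$. The weights of $\delta$ are integers, so $s_\sigma\in\mathbb Z_{(p)}$. A prime-to-$p$ power of $\delta$ is then crystalline, which contradicts wildness. ∎

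Uniqueness in Theorem A now follows by density.

*Proof of Corollary B.* Apply Theorem A to $V^*(1)$, with the intervals $[1-b_\sigma,1-a_\sigma]$, and substitute $-k$ for $k$. This gives a map $\mathrm{Exp}'$ for the Tate dual of $V_N$, in which the role of $m$ is played by $1-n$. Define $\mathcal L_V$ by
$$[x',\mathcal L_V(\kappa)]={\rm inv}\big(\mathrm{Exp}'(x')\cup\kappa\big).$$

For $n\le0$, the required formula follows from the first formula of Theorem A and §2.3(3). For $n\ge1$ and $\kappa(k)=\exp X$, antisymmetry of the cup product gives
$${\rm inv}\big(\mathrm{Exp}'(x')(k)\cup\exp X\big)=-\big[X,\exp^*(\mathrm{Exp}'(x')(k))\big].$$
The reciprocity law then gives the formula in this case too.

Where all $n_\tau\ge1$, the composite $\mathcal L_V\circ\mathrm{Exp}_V$ acts on $D_\sigma$ by
$$\Gamma^*(1-n)\Gamma^*(m)\,\mathfrak c^{1+m-n}=(-1)^{n-1}n(n+1)\cdots(m-1)\,\mathfrak c^{1+m-n}.$$
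By density this holds everywhere. Both modules are projective of the same rank, so the last assertion follows. ∎

### 4.4 Selmer Groups

*Proof of Corollary D.* For each $v\mid p$, apply Theorem A to a list of characters containing the $\psi_j|_{G_{E_v}}$, and restrict to $\mathbb Z^s$.

Fix a chamber. For each $\sigma$, choose a subspace $D_\sigma^+\subset D_\sigma$ as follows.

- If $n_\sigma\ge1$ on the chamber, take $D_\sigma^+=D_\sigma$.
- If $m_\sigma\le0$ on the chamber, take $D_\sigma^+=0$.
- Otherwise $m_\sigma\geq 1$ is constant, and we take a complement of $\mathfrak c^{-m_\sigma}{\rm Fil}^{w_\sigma}D_\sigma$.

Let $D_v^+$ be the sum of these over the embeddings of $E_v$. By Theorem A and §2.3(4), the map $\mathrm{Exp}(k)$ sends $D_v^+$ isomorphically onto $H^1_f(E_v,V\otimes\psi^k)$, for every $k$ in the chamber.

Let $S$ consist of the places above $p$ and the ramified places. For $v\mid p$, put $U_v=\mathcal A_N\otimes_LD_v^+[-1]$, mapping to $R\Gamma(E_v,V_N)$ by $\mathrm{Exp}$. For the other finite $v\in S$, let $U_v$ be the unramified cohomology of $V_N$. Choose $N$ so that each $\psi_j^N$ is unramified at these places. Inertia then acts constantly on each coset, so $U_v$ is perfect and commutes with base change.

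The required complex is the fibre of
$$R\Gamma(G_{E,S},V_N)\oplus\bigoplus_vU_v\longrightarrow\bigoplus_vR\Gamma(E_v,V_N).$$
At a point of the chamber, each $U_v$ computes the local $H^0$ and $H^1_f$. So $H^1$ of the specialised complex is the Bloch–Kato Selmer group.

If $s=1$, all large $k$ lie in one chamber. On each coset, the dimension of $H^1$ is constant outside the zeros of a non-zero one-variable Tate series. There are finitely many such zeros. ∎

*Proof of Corollary E.* Fix a CM type $\Phi$, and consider the complex just constructed for the corresponding chamber. Its local condition at $p$ is given by $D_\Phi=\bigoplus_{\sigma\in\Phi}D_\sigma$. We specialise it outside the chamber, at the Tate twist $W=V\otimes\chi_{\rm cyc}^n$ with $n\ge2$. There its $H^1$ consists of global classes whose localisation at $p$ lies in $\exp(D_\Phi)$.

The weak Leopoldt theorem for cyclotomic towers [NSW08, X, §3] shows that $H^2(G_{E,S},W)$ and $H^2(G_{E,S},W^*(1))$ vanish for all but finitely many $n$. Take such an $n$. The local $H^1$ vanishes away from $p$, so Poitou–Tate duality shows that localisation at $p$ is injective on $H^1(G_{E,S},W)$.

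Since $V$ is totally even, the Euler characteristic formula over $E^+$ shows that ${\rm Gal}(E/E^+)$ acts on $H^1(G_{E,S},W)$ by a sign. On the local cohomology at $p$, which $\exp$ identifies with $D_\Phi\oplus D_{\bar\Phi}$, this group exchanges the two summands. So no non-zero global class localises into $\exp(D_\Phi)$.

Every coset of $N\mathbb Z^s$ in $\mathbb Z\times(N\mathbb Z)^{s-1}$ contains such a Tate twist. On each of these cosets, $H^1$ therefore vanishes outside the zeros of a non-zero Tate series. Those zeros form a closed subset of $\mathbb Z_p^s$ of measure zero, so the lattice points among them have density zero. The critical $k$ have positive density, and there are finitely many CM types. ∎

## 5 The Tame Case

We prove Theorem C on one coset at a time, replacing $N$ by a multiple when convenient. The coset corresponds to a polydisc of characters
$$\eta_s=\eta_0\prod_\tau(\chi_\tau^N)^{s_\tau}.$$
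In this section $w_\tau=w_\tau(\eta_0)+Ns_\tau$ denotes the $\tau$-weight of $\eta_s$.

Call $s\in\mathbb Z_p^\Sigma$ *classical* if all the $w_\tau$ are integers. Then $\eta_s$ is de Rham, with tame Weil–Deligne representation. Call $s$ *good* if $\eta_s$ is crystalline and $\sum w_\tau\notin\{0,[K:\mathbb Q_p]\}$. By weak admissibility, §2.3(4) applies at good points. Away from the characters $1$ and $\chi_{\rm cyc}$, the module $H^1$ is locally free and commutes with base change.

### 5.1 Two Analytic Families

**Lemma 5.1.** *Let $H$ be a hyperplane $w_\tau=n$ through a classical point, with $n\le0$, and let $\kappa$ be an analytic family of classes on $H$. If $\exp^*(\kappa(s))_\tau=0$ on a dense set of classical points of $H$, then this holds at all classical points of $H$.*

*Proof.* Take $\rho<p^{-u_K}$ and a classical point $s_1\in H$. Choose a basis $X'$ of $D_{\rm dR}(\eta_{s_1}^{-1}\chi_{\rm cyc})_\tau$. By tameness, Theorem F(1) and Lemma 2.3, it lies in $L\otimes B_\rho[1/y]$.

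For $\tau'\ne\tau$, the $\tau$-component of the period of $\chi_{\tau'}$ is topologically torsion. Multiplying $X'$ by analytic powers of these components gives an analytic family $X'(s)$ on $H$. It is a basis of $D_{\rm dR}(\eta_s^{-1}\chi_{\rm cyc})_\tau$ at every classical point.

By Lemma 2.4, the cocycles $g\mapsto(1-g)\theta({\rm reg}X'(s))$ form an analytic family representing $\exp X'(s)$. Its cup product with $\kappa$ is an analytic function on $H$, with values $[X'(s),\exp^*\kappa(s)]$ at classical points. The lemma follows by density. ∎

**Lemma 5.2.** *There are positive rational numbers $\mu_\tau$ with the following property, for sufficiently divisible $N$. Let $s$ be good, and let*
$$H=\Big\{s+v:\sum_\tau\mu_\tau v_\tau=0\Big\}.$$
*There is an analytic family of classes $Y$ on $H$ such that, at each good point $s+v$ with $v\in\mathbb Z^\Sigma$, the value of $Y$ is the exponential of a basis of $D_{\rm dR}(\eta_{s+v})$ over $L\otimes K$.*

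*Proof.* For an interval $I$, let $\widetilde B^I$ be the completion of $A_{\inf}[1/p,1/[p^\flat]]$ for the valuations
$$\sum p^n[x_n]\longmapsto\min_n\big(n+\nu\,v(x_n)\big),\qquad\nu\in I.$$
Take a rational $\nu\in(1/p,1)$, and put $I=[\nu,p\nu]$ and $J=\{\nu\}$. We use the following facts from [FF18] and [FS21, §II.2].

- The sequence $0\to\mathbb Q_p\to\widetilde B^I\xrightarrow{\varphi-1}\widetilde B^J\to0$ is exact.
- The element $t$ generates $\ker\theta$ in $\widetilde B^I$ and is a unit in $\widetilde B^J$.
- The ring $\widetilde B^I[1/t]$ contains $B_e$ and the periods of crystalline representations.

Let $\partial$ be the connecting map of the exact sequence. Consider a good character $\eta$ and $f\in D_{\rm cris}(\eta)$, and put $x=(\varphi-1)^{-1}f$. Choose $b\in B_e\otimes\eta$ with the same polar part as $x$. Then $x-b\in\widetilde B^I\otimes\eta$ is a preimage of $f$ under $\varphi-1$. Hence
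$$\partial f=-\exp x.$$

Let $K_0$ be the maximal unramified subfield of $K$, with residue field $\mathbb F_q$. Fix one factor of $L\otimes K_0$. Frobenius permutes the factors cyclically. So if $f\ne0$ lies in the fixed factor, then $x$ is non-zero in every factor, and is a basis of $D_{\rm dR}(\eta)$.

The Lubin–Tate period is $\sum_{n\in\mathbb Z}\pi^n[\xi^{q^{-n}}]$, where $\pi$ is the uniformiser defining $\chi_{\rm LT}$ and $\xi\in\mathfrak m_{C^\flat}$ is non-zero [FF18, §4.4]. In our fixed factor, $G_K$ therefore acts through $\chi_\tau$ on
$$t_\tau=\sum_{n\in\mathbb Z}\tau(\pi)^n\big[\xi^{p^{i_\tau}q^{-n}}\big],$$
for a suitable integer $i_\tau$. Choose $\nu$ outside a discrete set, so that each of these series has a single dominant term in $L\otimes\widetilde B^J$. Then
$$t_\tau=\tau(\pi)^{n_\tau}[\xi^{\mu_\tau}](1+h_\tau),\qquad\mu_\tau\in p^{\mathbb Z},\quad\|h_\tau\|<1.$$

Let $f$ be a basis of the fixed factor of $D_{\rm cris}(\eta_s)$. On $H$, consider the analytic family
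$$f(v)=f\prod_\tau(1+h_\tau)^{-Nv_\tau}.$$
For integral $v$, the powers of $[\xi]$ cancel, so $f(v)$ is a non-zero scalar multiple of $f\prod_\tau t_\tau^{-Nv_\tau}$. This is a basis of the fixed factor of $D_{\rm cris}(\eta_{s+v})$. By density, the whole family is $G_K$-invariant.

The exact sequence of Banach spaces stays exact after completed tensor product with $\mathcal O(H)$. So we may take $Y=\partial f(v)$. ∎

### 5.2 Proof of Theorem C

Let $\kappa$ be as in the theorem.

*Step 1.* Let $\tau\ne\sigma$. Take a hyperplane $w_\tau=n\le-M$ through a point of $\mathbb Z^\Sigma$. The points of $\mathcal C$ are dense in it. By Lemma 5.1,
$$\exp^*(\kappa(s))_\tau=0\quad\text{at every classical point of this hyperplane.}\tag{5}$$

*Step 2.* The polydisc contains crystalline points. Indeed, let $p^a$ be the exact power of $p$ dividing $N$, and assume $q-1\mid N$. Let $[\bar\chi_\sigma]$ be the Teichmüller lift of the reduction of $\chi_\sigma$. For $j\in p^a\mathbb Z$, the point $s_1$ with $\sigma$-coordinate $j/N$ and all other coordinates zero has character
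$$\eta_0\,\chi_\sigma^j\,[\bar\chi_\sigma]^{-j}.$$
On inertia, $\eta_0$ is a crystalline character times a power of $[\bar\chi_\sigma]$. So some $j$ makes this point crystalline. Every point of $\Lambda=s_1+\mathbb Z^\Sigma$ is then crystalline.

By (5), $\kappa(s)$ lies in the line $H^1_f$ at each good $s\in\Lambda$ with $w_\sigma\ge1$ and all other weights $\le-M$.

*Step 3.* Fix $\tau\ne\sigma$, which is possible as $K\ne\mathbb Q_p$. Let $s\in\Lambda$ be a good point with $w_\tau\ge1$ and all other weights $\le0$. Take $H$ and $Y$ from Lemma 5.2.

The $\mu_{\tau'}$ are positive, so the points considered in Step 2 are dense in $H$. Here the requirement of goodness removes at most two proper hyperplanes of $H$, because $s$ is good. At those points $Y$ spans $H^1_f$. Hence $\kappa\wedge Y=0$ on the locus of $H$ where $H^1$ is locally free.

At $s$ itself, $Y(s)$ also spans $H^1_f$. So $\kappa(s)\in H^1_f$, and in particular $\exp^*(\kappa(s))_\sigma=0$.

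*Step 4.* The points of Step 3 are dense in each hyperplane $w_\sigma=n\le0$ which meets $\Lambda$. By Lemma 5.1, $\exp^*(\kappa)_\sigma$ vanishes at every classical point of these hyperplanes.

Together with (5), this gives $\exp^*\kappa(s)=0$ at every $s\in\Lambda$ whose weights are all $\le-M$. At such points $H^1_f=0$, so $\kappa(s)=0$. These points are dense. Hence $\kappa$ vanishes away from the characters $1$ and $\chi_{\rm cyc}$, and in particular on $\mathcal C$. ∎

## References

- [AI24] F. Andreatta, A. Iovita, *Katz type $p$-adic $L$-functions for primes $p$ non-split in the CM field*, arXiv:1905.00792.
- [AS02] A. Abbes, T. Saito, *Ramification of local fields with imperfect residue fields*, Amer. J. Math. 124 (2002).
- [Ber02] L. Berger, *Représentations $p$-adiques et équations différentielles*, Invent. Math. 148 (2002).
- [Ber03] L. Berger, *Bloch and Kato's exponential map: three explicit formulas*, Doc. Math., Extra Vol. Kato (2003).
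- [BF17] L. Berger, L. Fourquaux, *Iwasawa theory and $F$-analytic Lubin–Tate $(\varphi,\Gamma)$-modules*, Doc. Math. 22 (2017).
- [BK90] S. Bloch, K. Kato, *$L$-functions and Tamagawa numbers of motives*, The Grothendieck Festschrift I (1990).
- [BKNO26] A. Burungale, S. Kobayashi, K. Nakamura, K. Ota, *Anticyclotomic Iwasawa theory of CM elliptic curves at ramified primes*, arXiv:2608.06879.
- [BKO21] A. Burungale, S. Kobayashi, K. Ota, *Rubin's conjecture on local units in the anticyclotomic tower at inert primes*, Ann. of Math. 194 (2021).
- [Col98] P. Colmez, *Théorie d'Iwasawa des représentations de de Rham d'un corps local*, Ann. of Math. 148 (1998).
- [Col08] P. Colmez, *Conducteur d'Artin d'une représentation de de Rham*, Astérisque 319 (2008).
- [Dwo62] B. Dwork, *On the zeta function of a hypersurface*, Publ. Math. IHÉS 12 (1962).
- [FF18] L. Fargues, J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge $p$-adique*, Astérisque 406 (2018).
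- [FS21] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.
- [FW23] Y. Fan, X. Wan, *$p$-adic Waldspurger formula for non-split primes and converse of Gross–Zagier and Kolyvagin theorem*, arXiv:2304.09806.
- [Kat93] K. Kato, *Lectures on the approach to Iwasawa theory for Hasse–Weil $L$-functions via $B_{\rm dR}$*, Lecture Notes in Math. 1553 (1993).
- [Man24] M. Manji, *Iwasawa theory for GU(2,1) at inert primes*, arXiv:2409.05664.
- [Nak14] K. Nakamura, *Iwasawa theory of de Rham $(\varphi,\Gamma)$-modules over the Robba ring*, J. Inst. Math. Jussieu 13 (2014).
- [NSW08] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer (2008).
- [Pot13] J. Pottharst, *Analytic families of finite-slope Selmer groups*, Algebra Number Theory 7 (2013).
- [PR94] B. Perrin-Riou, *Théorie d'Iwasawa des représentations $p$-adiques sur un corps local*, Invent. Math. 115 (1994).
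- [RJ18] J. Rodrigues Jacinto, *$(\varphi,\Gamma)$-modules de de Rham et fonctions $L$ $p$-adiques*, Algebra Number Theory 12 (2018).
- [SaV24] T. Sano, O. Venjakob, *On Lubin–Tate regulator maps and Kato's explicit reciprocity law*, arXiv:2412.12429.
- [ScV23] P. Schneider, O. Venjakob, *Reciprocity laws for $(\varphi_L,\Gamma_L)$-modules over Lubin–Tate extensions*, arXiv preprint (2023).
- [Ser79] J.-P. Serre, *Local Fields*, Springer (1979).
- [Sin26] K. Singhal, *Coleman isomorphisms in syntomic cohomology and THH*, arXiv preprint (2026).
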